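\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathsf D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ff}{\mathfrak f}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bw}{\mathbf w}
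\newcommand{\id}{\mathrm{id}}
\newcommand{\Wi}{\mathrm{Wishart}^{-1}}
\DeclareMathOperator{\tr}{tr}

\title{Inverse-Wishart polymers and the extended directed landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The inverse-Wishart polymer is a nonlinear recursion for $d\times d$ positive definite matrices which reduces to the log-gamma polymer when $d=1$. We determine its space-time scaling limit from general initial conditions, for every $d$ and every admissible parameter. The logarithms of the mixed discriminants of the partition functions converge to the solution of a variational problem for $d$ disjoint paths in a single directed landscape. The proof combines a linearization of the recursion with a new $d$-parameter family of stationary measures. We also prove the two laws of large numbers conjectured by Barraquand and Ouyang, on the quadrant and on a strip.
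\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Preface}
At large scales, a planar directed polymer is expected to be described by the directed landscape, the universal object of the Kardar-Parisi-Zhang (KPZ) class constructed in \cite{DOV}. For the log-gamma polymer this is now a theorem. The free energy was computed in \cite{Sep}, Tracy-Widom fluctuations were obtained in \cite{BCR,BCD} from the formulas of \cite{COSZ}, and convergence to the landscape was proved in \cite{Zha}. The landscape also assigns last passage values to families of disjoint paths. This \emph{extended landscape} was introduced in \cite{DZ21}, where it is shown to be the limit of multi-path Brownian last passage percolation.

\medskip
Much less is known about polymers with matrix-valued disorder. A semi-discrete model was introduced in \cite{OC}, the inverse-Wishart polymer in \cite{ABO}, and a matrix stochastic heat equation in \cite{KLD}. These evolutions are nonlinear, so that sums over paths and subadditivity are lost. Barraquand and Ouyang \cite{BO} constructed a one-parameter family of stationary measures for the inverse-Wishart polymer, confirming a prediction of \cite{KLD}. They conjectured laws of large numbers on the quadrant and on a strip, and showed that for $d\ge3$ the free energy on the quadrant cannot be the one suggested by their stationary measures. Behind these conjectures lies the question of the universality class. The model has $d$ height functions, the logarithms of its eigenvalues, and one would like to know what replaces the KPZ fixed point \cite{MQR} for such a system.

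\medskip
We answer this question. The quantity which has an autonomous evolution in the limit is a function of $d$ spatial variables, the logarithm of the \emph{mixed discriminant} of the partition functions at $d$ points. It evolves by the variational formula of the KPZ fixed point, with one path replaced by $d$ disjoint paths (Theorem \ref{thm:main}). All $d$ eigenvalues are therefore driven by the same landscape. No non-intersection constraint is present in the model: it appears only in the limit.

\medskip
The proof has three parts. We first realize the partition functions, up to a small error in total variation, as Gram matrices of the solutions of a \emph{linear} equation in a space of very large dimension. This construction is suggested by the Gaussian representation of infinite invariant random matrices \cite{OV}. Anticoncentration \cite{CW} then shows that mixed discriminants evolve almost linearly, through a random kernel on $k$-tuples of points. Second, for $k=1$ we identify the limit of this kernel from the scalar theorem \cite{Zha} and the characterization of the landscape in \cite{DZ24}. This yields a lower bound by disjoint paths for every $k$. Third, we construct stationary measures under which this lower bound is attained in expectation, hence almost surely. Their support is large enough to force the matching upper bound on the kernel. In the limit, these measures become the multi-path Busemann functions of \cite{DV24}, whose positive temperature analogue for scalar polymers is studied in \cite{BLD}.

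\subsection{Scaling limit of the inverse-Wishart polymer}

\subsubsection{Notations}
Let $\mathcal P_k$ be the cone of real $k\times k$ positive definite matrices. We write $|X|$ for the determinant, $\lambda_1(X)\ge\dots\ge\lambda_k(X)$ for the eigenvalues, and $X\star Y=Y^{1/2}XY^{1/2}$. Inequalities between symmetric matrices refer to the positive semidefinite order. The measure $d\mu(X)=|X|^{-(k+1)/2}\prod_{i\le j}dX_{ij}$ is invariant under inversion and under the congruences $X\mapsto g^TXg$, $g\in \mathrm{GL}_k$. For $a>\frac{k-1}2$, the law $\Wi(a)$ has $\mu$-density proportional to $|X|^{-a}e^{-\tr X^{-1}}$. Throughout the paper we fix $d\ge1$ and $\theta>\frac{d-1}4$, and we set
\begin{equation}
\kappa=\theta-\frac{d-1}4,\qquad \nu_k=\Wi\Big(2\kappa+\frac{k-1}2\Big)\ \text{ on }\mathcal P_k .
\end{equation}
Thus $\nu_d=\Wi(2\theta)$, and $\nu_1$ is the inverse-gamma law of shape $2\kappa$. The digamma function is denoted by $\psi$.

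The mixed discriminant of symmetric $k\times k$ matrices is
\[
\D(X_1,\dots,X_k)=\frac1{k!}\,\partial_{\zeta_1}\cdots\partial_{\zeta_k}|\zeta_1X_1+\dots+\zeta_kX_k| .
\]
It is symmetric and multilinear, and $\D(X,\dots,X)=|X|$. For a matrix-valued function $Z$ and $\bx=(x_1,\dots,x_k)$ we put $\D(Z;\bx)=\D(Z(x_1),\dots,Z(x_k))$. We write $\R^k_\le$ and $\R^k_<$ for the weakly and strictly increasing $k$-tuples, and $x^k=(x,\dots,x)$. Functions on $\R^k_\le$ are identified with symmetric functions on $\R^k$.

\subsubsection{The model}
A vertex $(n,m)\in\ZZ^2$ has \emph{position} $x=n-m$ and \emph{level} $\ell=n+m$. We use both notations $Z(n,m)=Z_\ell(x)$.

\begin{definition}[Inverse-Wishart polymer]
Let the weights $W_\ell(x)$ be independent with law $\Wi(2\theta)$ on $\mathcal P_d$. An initial condition is a possibly random family $(Z_0(x))_{x\in2\ZZ}$ of positive semidefinite matrices, independent of the weights. For $\ell\ge1$ the partition functions are given by
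\begin{equation}\label{eq:rec}
Z_\ell(x)=W_\ell(x)\star S_\ell(x),\qquad S_\ell(x)=Z_{\ell-1}(x-1)+Z_{\ell-1}(x+1).
\end{equation}
\end{definition}

The model of \cite{ABO}, which we call the \emph{delta model}, starts from $Z(1,1)\sim\Wi(2\theta)$ and from $0$ at the other vertices of level $2$. It is covered by the definition after a translation.

\subsubsection{The extended landscape}
Let $\cL(x,s;y,t)$, $s<t$, be the directed landscape. The length $\|\pi\|_\cL$ of a continuous path $\pi:[s,t]\to\R$ is the infimum of $\sum_j\cL(\pi(t_{j-1}),t_{j-1};\pi(t_j),t_j)$ over all subdivisions of $[s,t]$. For $\bx,\by\in\R^k_\le$, the extended landscape of \cite{DZ21} is
\begin{equation}\label{eq:ext}
\cL(\bx,s;\by,t)=\sup\sum_{i=1}^k\|\pi_i\|_\cL ,
\end{equation}
where $\pi_i$ goes from $(x_i,s)$ to $(y_i,t)$ and $\pi_1<\dots<\pi_k$ on $(s,t)$.

\subsubsection{Convergence from general initial conditions}
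For $N\ge1$ let
\[
\sigma_N=\big(-\psi''(\kappa)N\big)^{1/3},\qquad \chi_N=2\sigma_N^2/\psi'(\kappa).
\]
The rescaled lattice is the image of the lattice under $(x,\ell)\mapsto(x/\chi_N,\ell/2N)$. The \emph{height function} of a field $Z$ of $k\times k$ positive semidefinite matrices is
\begin{equation}\label{eq:height}
\fh^N\Big(\frac{\bx}{\chi_N},\frac\ell{2N}\Big)=\frac{\log\D(Z_\ell;\bx)+k\ell\psi(\kappa)}{\sigma_N}\in[-\infty,\infty).
\end{equation}
For nonempty $I\subset\{1,\dots,d\}$, we denote by $\fh^N_I$ the height function of the $I\times I$ submatrices of the polymer. It has $\#I$ spatial arguments.

Functions $F_N$ on the rescaled lattices converge \emph{locally uniformly} to $F$ if $F_N(u_N)\to F(u)$ whenever $u_N$ tends to a point $u$ of the domain of $F$. They converge \emph{in the hypograph sense} if, for each $u$, we have $\limsup F_N(u_N)\le F(u)$ for all sequences $u_N\to u$, and $F_N(u_N)\to F(u)$ for at least one. Random functions converge in distribution if they can be coupled so that the convergence is almost sure.

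\begin{theorem}\label{thm:main}
Consider polymers whose initial condition depends on $N$, and a collection $\mathcal J$ of nonempty subsets of $\{1,\dots,d\}$. Assume that:
\begin{enumerate}
\item[(a)] jointly in $I\in\mathcal J$, the functions $\fh^N_I(\cdot,0)$ converge in distribution, in the hypograph sense, to upper semicontinuous functions $\ff_I\not\equiv-\infty$;
\item[(b)] for $I\in\mathcal J$, the variables $\sup_\bx\fh^N_I(\bx,0)/(1+\|\bx\|)$ are bounded above in probability.
\end{enumerate}
Then, jointly in $I\in\mathcal J$, in distribution and locally uniformly on $\{t>0\}$,
\begin{equation}\label{eq:main}
\fh^N_I(\by,t)\longrightarrow\max_{\bx\in\R^{\#I}_\le}\big\{\ff_I(\bx)+\cL(\bx,0;\by,t)\big\},
\end{equation}
where $\cL$ is one directed landscape, independent of $(\ff_I)_{I\in\mathcal J}$.
\end{theorem}

Theorem \ref{thm:main} is proved in Section \ref{sec:conv}.

\begin{example}
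Let $e_1,\dots,e_d$ be the standard basis and $Z_0(x)=\sum_i\mathbf 1_{x=w_i^N}\,e_ie_i^T$, where $\bw^N/\chi_N\to\bw\in\R^d_\le$. For $I=\{1,\dots,d\}$ the limit in \eqref{eq:main} is $\cL(\bw,0;\by,t)$. Thus every choice of endpoints in \eqref{eq:ext} occurs in the model.
\end{example}

\begin{corollary}[Eigenvalues]\label{cor:eig}
Let $Z_0(x)=\exp(\sigma_Nf_N(x/\chi_N))\,\id$, where $f_N\to f\not\equiv-\infty$ in the hypograph sense and $f_N(x)\le C(1+|x|)$. Then, jointly in $k\le d$, in distribution and locally uniformly in $(y,t)=(x/\chi_N,\ell/2N)\in\R\times(0,\infty)$,
\[
\sum_{i=1}^k\frac{\log\lambda_i(Z_\ell(x))+\ell\psi(\kappa)}{\sigma_N}\longrightarrow\max_{\bx\in\R^k_\le}\Big\{\sum_{i=1}^kf(x_i)+\cL(\bx,0;y^k,t)\Big\}.
\]
For the delta model the same holds with limit $\cL(0^k,0;y^k,t)$.
\end{corollary}

\begin{proof}
The sum of the principal $k\times k$ minors lies between $\lambda_1\cdots\lambda_k$ and $\binom dk\lambda_1\cdots\lambda_k$. Apply Theorem \ref{thm:main} to all $I$. In the first case $\ff_I(\bx)=\sum_if(x_i)$. In the second, $\ff_I$ is $0$ at the origin and $-\infty$ elsewhere.
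\end{proof}

At the single time $t=1$, the limit for the delta model is the sum of the top $k$ curves of the parabolic Airy line ensemble \cite{DZ21}.

\subsection{Stationary measures}
Let $\mathcal T$ be the group of upper triangular $d\times d$ matrices with positive diagonal. Each $Z\in\mathcal P_d$ equals $R^TR$ for a unique $R\in\mathcal T$. The \emph{pivots} $p_i(Z)=R_{ii}^2$ are the ratios of consecutive leading minors of $Z$. For $\alpha\in(0,\infty)^d$, let $\tau_\alpha$ be the law of a matrix $T\in\mathcal T$ with independent entries, where $T_{ii}^2\sim\mathrm{Gamma}(\alpha_i)$ and $T_{ij}\sim\mathcal N(0,\frac12)$ for $i<j$. The law of $T^TT$ is known as a Riesz distribution; see \cite[Chapter VII]{FK} for the underlying integrals.

\begin{definition}[Riesz walk]
Let $\alpha\in(0,2\kappa)^d$ and $\beta_i=2\kappa-\alpha_i$. A family $Z=R^TR$ indexed by a down-right path of $\ZZ^2$ is a Riesz walk of parameter $\alpha$ if each right step replaces $R$ by $T^{-1}R$ with $T\sim\tau_\alpha$, each down step replaces $R$ by $TR$ with $T\sim\tau_\beta$, and all these matrices $T$ are independent.

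Take such a walk along the bi-infinite staircase through levels $0$ and $-1$, normalized by $Z(0,0)=\id$. The \emph{stationary polymer} of parameter $\alpha$ has as initial condition the restriction of this walk to level $0$.
\end{definition}

\begin{theorem}\label{thm:stat}
Consider the stationary polymer of parameter $\alpha\in(0,2\kappa)^d$.
\begin{enumerate}
\item[(i)] Along every down-right path in $\{\ell\ge0\}$ it is a Riesz walk of parameter $\alpha$.
\item[(ii)] For each $i$, the field $(p_i(Z_\ell(x)))_{\ell\ge0,x}$ has the law of the scalar stationary polymer with weights $\nu_1$ and parameter $\alpha_i$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:stat} is proved in Section \ref{sec:stat}.

\begin{remark}
The Wishart walks of \cite{BO} correspond to $\alpha_i=\theta-u-\frac{d-i}2$, which requires $\theta>\frac{d-1}2$. Riesz walks exist for all $\theta>\frac{d-1}4$. By (i), the mean growth rate of $\log|Z(n,n)|$ is $-\sum_i(\psi(\alpha_i)+\psi(\beta_i))$. It is minimal only at $\alpha=(\kappa,\dots,\kappa)$, which is not a Wishart walk when $d\ge2$. This is why the Wishart walks predict the wrong free energy.
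\end{remark}

\subsection{Laws of large numbers}
The model on a strip of width $L\ge1$ \cite[Definition 1.16]{BO} lives on $\{0\le m\le n\le m+L\}$. It starts from matrices $Z(n,0)\in\mathcal P_d$, $0\le n\le L$, independent of the weights, and follows \eqref{eq:rec} with the terms outside the strip omitted. The weights have law $\Wi(\theta+u)$ when $n=m$, law $\Wi(\theta+v)$ when $n=m+L$, and law $\Wi(2\theta)$ otherwise. The next theorem establishes Conjectures 1.13 and 1.20 of \cite{BO}.

\begin{theorem}\label{thm:lln}
\begin{enumerate}
\item[(i)] In the delta model, $n^{-1}\log|Z(n,n)|\to-2d\,\psi(\kappa)$ almost surely.
\item[(ii)] On the strip, for all $\theta+u,\theta+v>\frac{d-1}2$, the sequence $n^{-1}\log|Z(n,n)|$ converges almost surely to a constant which does not depend on the initial condition. If $u+v=0$, the constant is $-\psi_d(\theta-u)-\psi_d(\theta+u)$, where $\psi_d(a)=\sum_{i=0}^{d-1}\psi(a-\frac i2)$.
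\end{enumerate}
\end{theorem}

\subsection*{Outline of the rest of the paper}
Section \ref{sec:lin} constructs the linear model. Section \ref{sec:stat} treats the stationary measures and their mixed discriminants. Theorem \ref{thm:main} is proved in Section \ref{sec:conv}, and Theorem \ref{thm:lln} in Section \ref{sec:lln}.

\section{Linearization of the recurrence}\label{sec:lin}

\subsection{Preliminaries}
If $X_i=V_i^TV_i$, where each $V_i$ has $k$ columns, the Cauchy-Binet formula gives
\begin{equation}\label{eq:CB}
\D(X_1,\dots,X_k)=\frac1{k!}\sum_{v_1,\dots,v_k}\det(v_1,\dots,v_k)^2,
\end{equation}
where $v_i$ runs over the rows of $V_i$. Hence $\D$ is nonnegative, and nondecreasing in each argument, on positive semidefinite matrices.

\begin{lemma}\label{lem:corner}
Let $k\le j$, $W_j\sim\nu_j$ and $W_k\sim\nu_k$. For a positive semidefinite $j\times j$ matrix $S$ and a $j\times k$ matrix $B$, the matrices $B^T(W_j\star S)B$ and $W_k\star(B^TSB)$ have the same law.
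\end{lemma}

\begin{proof}
The inverse of the $k\times k$ corner of $W_j$ is a Schur complement of $W_j^{-1}$. It is therefore Wishart, with parameter lowered by $\frac{j-k}2$ \cite[Theorem 3.2.10]{Mui}. So the corner has law $\nu_k$. By orthogonal invariance, so does $O^TW_jO$ for any $j\times k$ matrix with $O^TO=\id$. It remains to write $S^{1/2}B=O(B^TSB)^{1/2}$.
\end{proof}

In particular, the dynamics commutes in law with congruences, principal submatrices of size $k$ form a polymer with weights $\nu_k$, and each diagonal entry is a log-gamma polymer.

\begin{lemma}\label{lem:CW}
Let $F$ be a nonnegative polynomial of degree at most $2k$ in any finite number of independent Gaussian variables. Then $F=e^\varepsilon\,\E F$, where
\begin{equation}\label{eq:eps}
\PP(|\varepsilon|>a)\le C_ke^{-a/2k},\qquad a\ge0,
\end{equation}
and $C_k$ depends only on $k$.
\end{lemma}

\begin{proof}
Take $\varepsilon=0$ if $F\equiv0$. Otherwise the upper tail is Markov's inequality. The lower tail is the Carbery-Wright inequality $\PP(F\le\delta\,\E F)\le Ck\delta^{1/2k}$, where $C$ is universal \cite[Theorem 8]{CW}.
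\end{proof}

\begin{lemma}\label{lem:match}
Let $\Xi$ be a matrix with independent centered Gaussian entries of variances $c_{ij}\ge0$. Let $P$ and $P'$ be deterministic matrices such that $P\Xi P'$ is $k\times k$. Then
\[
\E\det(P\Xi P')^2=\frac1{k!}\sum_{\mathbf i,\mathbf j}\det(P_{\mathbf i})^2\det(P'_{\mathbf j})^2\prod_{l=1}^kc_{i_lj_l},
\]
where $P_{\mathbf i}$ consists of the columns $i_1,\dots,i_k$ of $P$, and $P'_{\mathbf j}$ of the rows $j_1,\dots,j_k$ of $P'$.
\end{lemma}

\begin{proof}
By Cauchy-Binet, $\det(P\Xi P')$ is the sum of $\det(P_{\mathbf i})\det(P'_{\mathbf j})\prod_l\Xi_{i_lj_l}$ over the matchings $\{(i_l,j_l)\}_{l\le k}$ of $k$ rows of $\Xi$ with $k$ columns. Different matchings give orthogonal terms, and each matching has $k!$ orderings.
\end{proof}

\subsection{The linear model}
Let $H\ge d+2$ be an integer. To each vertex we attach the matrix $A_\ell(x)=(W/H)^{1/2}$ with $W\sim\nu_H$. To each edge from $(x',\ell-1)$ to $(x,\ell)$ we attach an $H\times H$ matrix $\Xi_\ell(x,x')$ of standard Gaussian variables. All these are independent. We regard $A_\ell$ as a block diagonal matrix, and $\Xi_\ell$ as a block matrix whose blocks vanish unless $|x-x'|=1$. For levels $s\le t$, put
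\[
G_{s,t}=A_t\,\Xi_t\,A_{t-1}\cdots\Xi_{s+1}\,A_s .
\]
Rows and columns are indexed by pairs $(x,a)$, where $x$ is a position and $1\le a\le H$. Each block of $G_{s,t}$ is a finite sum over paths. For $k$-tuples $\bx,\by$ on levels $s,t$, define the kernel
\begin{equation}\label{eq:K}
K_{s,t}(\bx,\by)=\frac1{k!}\sum_{\mathbf a,\mathbf b\in\{1,\dots,H\}^k}\Big(\det\big[G_{s,t}\big((y_i,a_i),(x_j,b_j)\big)\big]_{i,j=1}^k\Big)^2 .
\end{equation}
It is symmetric in $\bx$ and in $\by$. By transposition, the families $(K_{s,t}(\bx,\by))$ and $(K_{-t,-s}(\by,\bx))$ have the same law. We call this \emph{time reversal}.

\begin{definition}[Solutions]
A source on level $s$ is a family $S_s(x)=U(x)^TU(x)$ of $k\times k$ matrices, $k\le d$, independent of the variables above. Take further independent standard Gaussian matrices $\Xi(x)$ with $H$ rows, and put
\[
V_s(x)=A_s(x)\Xi(x)U(x),\qquad V_\ell=A_\ell\,\Xi_\ell V_{\ell-1}\quad(\ell>s).
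\]
The solution with this source is the field $Z_\ell(x)=V_\ell(x)^TV_\ell(x)$. For $\ell>s$ we define $S_\ell$ as in \eqref{eq:rec}. The solution with initial condition $Z_{s-1}$ is the one whose source $S_s$ is also given by \eqref{eq:rec}.
\end{definition}

Selecting columns of $V$ shows that the principal submatrices of a solution are solutions in the same environment.

\begin{proposition}\label{prop:law}
A solution has the law of the polymer \eqref{eq:rec} whose weights have the law $\nu_k^H$ of $W\star(\Xi^T\Xi/H)$. Here $W\sim\nu_k$ and $\Xi$ is an independent $H\times k$ standard Gaussian matrix. As $H\to\infty$, $\nu^H_k\to\nu_k$ in total variation. The logarithms of the eigenvalues under $\nu_k^H$ are bounded in $L^2$ uniformly in $H$.
\end{proposition}

\begin{proof}
Given the levels below $\ell$, the blocks $(\Xi_\ell V_{\ell-1})(x)$ are independent, and the rows of each block are independent centered Gaussian vectors of covariance $S_\ell(x)$. The same holds for $\Xi(x)U(x)$ when $\ell=s$. Hence the $Z_\ell(x)$ are conditionally independent, with the law of $(\Xi^TA_\ell(x)^2\Xi)\star S_\ell(x)$. Lemma \ref{lem:corner} with $B=\Xi/\sqrt H$ identifies the law of the weight.

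The matrix $\Sigma=\Xi^T\Xi/H$ tends to $\id$ in probability. By Scheff\'e's lemma, the law of $W\star S$ depends continuously on $S\in\mathcal P_k$ in total variation. This proves the convergence. The last claim follows from $\E\tr\Sigma=k$ and $\E\tr\Sigma^{-1}=kH/(H-k-1)$.
\end{proof}

\subsection{Evolution of mixed discriminants}
For tuples on consecutive levels, write $\bx'\sim\bx$ if $|x'_i-x_i|=1$ for all $i$. When $S_\ell$ is given by \eqref{eq:rec}, multilinearity gives $\D(S_\ell;\bx)=\sum_{\bx'\sim\bx}\D(Z_{\ell-1};\bx')$.

\begin{proposition}\label{prop:linear}
For a solution with source on level $s$, and for the kernel itself,
\begin{align}
\D(Z_t;\by)&=e^{\varepsilon}\sum_\bx\D(S_\ell;\bx)\,K_{\ell,t}(\bx,\by),&& s\le\ell\le t,\label{eq:lin1}\\
K_{s,t}(\bw,\by)&=e^{\varepsilon}\sum_{\bx'\sim\bx}K_{s,\ell-1}(\bw,\bx')\,K_{\ell,t}(\bx,\by),&& s<\ell\le t.\label{eq:lin2}
\end{align}
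The sums run over all $k$-tuples, ordered or not. The errors $\varepsilon$ depend on the arguments, and each satisfies \eqref{eq:eps}, whatever $H$ and the source.
\end{proposition}

\begin{proof}
For $\ell>s$ we have $V_t=G_{\ell,t}\Xi_\ell V_{\ell-1}$ and $G_{s,t}=G_{\ell,t}\Xi_\ell G_{s,\ell-1}$. Condition on everything except $\Xi_\ell$. By \eqref{eq:CB} and \eqref{eq:K}, each left side is a sum of squares of determinants of the form considered in Lemma \ref{lem:match}. That lemma shows that its conditional expectation is the sum on the right side. Now apply Lemma \ref{lem:CW}. For $\ell=s$, use the block diagonal matrix $(\Xi(x))_x$ in place of $\Xi_\ell$, and $U$ in place of $V_{\ell-1}$.
\end{proof}

\begin{lemma}\label{lem:minor}
Write $K=K_{s,t}$. For all $k$-tuples $\bx,\by$,
\[
\Big|\sqrt{k!\,K(\bx,\by)}-\prod_{i=1}^k\sqrt{K(x_i,y_i)}\Big|\le\sum_{\sigma\ne\id}\ \prod_{i=1}^k\sqrt{K(x_{\sigma(i)},y_i)},
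\]
where $\sigma$ runs over permutations.
\end{lemma}

\begin{proof}
Expand the determinant in \eqref{eq:K}. As an array indexed by $(\mathbf a,\mathbf b)$, the term of $\sigma$ has Euclidean norm $\prod_iK(x_{\sigma(i)},y_i)^{1/2}$. Apply the triangle inequality.
\end{proof}

\section{Stationary measures}\label{sec:stat}

\subsection{Proof of Theorem \ref{thm:stat}}
The main computation extends the one-layer Cauchy identity \cite[Lemma 3.2]{BO} from powers of the determinant to the functions $\Delta_a(X)=\prod_ip_i(X)^{a_i}$. These satisfy $\Delta_a(R^TXR)=\Delta_a(X)\Delta_a(R^TR)$ for $R\in\mathcal T$. Put
\[
a_i=\alpha_i+\tfrac{d-i}2,\qquad b_i=\beta_i+\tfrac{i-1}2,\qquad\text{so that}\quad\Delta_a(X)\Delta_b(X)=|X|^{2\theta}.
\]
Up to constants, the pullback of $\mu$ is $\prod_iT_{ii}^{-i}\,dT$ under $T\mapsto T^TT$, and $\prod_iT_{ii}^{i-d-1}\,dT$ under $T\mapsto(TT^T)^{-1}$. It follows that the steps of a Riesz walk have the $\mu$-densities
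\[
P^{\downarrow}(X,Y)=c_\downarrow\frac{\Delta_b(Y)}{\Delta_b(X)}e^{-\tr(YX^{-1})},\qquad
P^{\to}(X,Y)=c_\to\frac{\Delta_a(X)}{\Delta_a(Y)}e^{-\tr(XY^{-1})},
\]
with constants $c_\downarrow,c_\to$. Let $\rho(U\,|\,S)=c\,|S|^{2\theta}|U|^{-2\theta}e^{-\tr(SU^{-1})}$ be the $\mu$-density of $W\star S$ for $W\sim\nu_d$. Using $|X^{-1}+Y^{-1}|=|X+Y|/(|X||Y|)$, we find
\begin{equation}\label{eq:flip}
\begin{aligned}
P^\downarrow(X,U)\,P^\to(U,Y)&=Q(X,Y)\,\rho(U^{-1}\,|\,X^{-1}+Y^{-1}),\\
P^\to(X,U')\,P^\downarrow(U',Y)&=Q(X,Y)\,\rho(U'\,|\,X+Y),
\end{aligned}
\end{equation}
with the same function $Q(X,Y)=c^{-1}c_\downarrow c_\to\,\Delta_a(X)\Delta_b(Y)|X+Y|^{-2\theta}$.

Consider a Riesz walk started from $\id$ on a finite path, and a down step followed by a right step, with values $X,U,Y$. The recurrence replaces $U$ by $U'=W\star(X+Y)$ at the opposite corner of the unit square. The identities \eqref{eq:flip} have two consequences. First, the configuration on the new path is again a Riesz walk. Second, given the new configuration, $U^{-1}$ has the law of $W\star(X^{-1}+Y^{-1})$.

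Now restrict the stationary polymer to the region between the initial staircase and the path $(-n,n)\to(n,n)\to(n,-n)$. Congruence by an element of $\mathcal T$ changes neither the increments of $R$ nor the ratios of $p_i$ at two vertices. By Lemma \ref{lem:corner}, we may thus normalize the initial condition by $Z(-n,n)=\id$. Every down-right path of the region is part of a path obtained from the staircase by successive corner flips. This proves (i).

Choose a sequence of flips leading from the staircase to the top path. The successive configurations form a Markov chain. By the second consequence of \eqref{eq:flip}, in the reversed chain $Z^{-1}$ follows the polymer dynamics. By Lemma \ref{lem:corner}, the entry $(Z^{-1})_{dd}=1/p_d(Z)$ then follows the scalar dynamics with weights $\nu_1$. On the top path, $p_d(Z)$ is a scalar Riesz walk of parameter $\alpha_d$. These two facts determine the law of $p_d(Z)$ in the region. They involve only $\kappa$ and $\alpha_d$, so this law is the same as for $1\times1$ matrices. Dividing by the value at the origin proves (ii) for $i=d$. For $i<d$, apply this to the leading $i\times i$ corner, which is a stationary polymer with weights $\nu_i$ and parameter $(\alpha_1,\dots,\alpha_i)$.\qed

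\subsection{Mixed discriminants of a Riesz walk}
For $\bx\in\R^k_\le$ and $\bz\in\R^{k-1}_\le$, write $\bz\prec\bx$ if $x_1\le z_1\le x_2\le\dots\le z_{k-1}\le x_k$. For continuous functions $f=(f_1,\dots,f_k)$, and with $f_0=0$, define
\begin{equation}\label{eq:Phi}
\Phi f(\bx)=\max_{\bx=\bz^{(1)}\succ\dots\succ\bz^{(k)}}\ \sum_{i=1}^k\ \sum_{j=1}^{k+1-i}(f_i-f_{i-1})(z^{(i)}_j).
\end{equation}
For functions on a lattice, the maximum is taken over lattice points. Equivalently,
\begin{equation}\label{eq:Phirec}
\Phi f(\bx)=\max_{\bz\prec\bx}\Big\{\sum_{j=1}^kf_1(x_j)-\sum_{j=1}^{k-1}f_1(z_j)+\Phi(f_2,\dots,f_k)(\bz)\Big\}.
\end{equation}
Adding constants $c_i$ to the $f_i$ adds $\sum_ic_i$ to $\Phi f$. Moreover,
\begin{equation}\label{eq:Lip}
|\Phi f(\bx)-\Phi g(\bx)|\le k^2\max_i\sup_{|z|\le\|\bx\|}|f_i(z)-g_i(z)|.
\end{equation}
If lattice functions converge locally uniformly to continuous functions, then so do their images under $\Phi$, by induction from \eqref{eq:Phirec}.

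\begin{proposition}\label{prop:GT}
Let $Z$ be one level of the $k\times k$ stationary polymer with weights $\nu_k$ and parameter $(\kappa,\dots,\kappa)$. There are $C,c>0$ such that, with probability at least $1-Ce^{-c\log^2N}$,
\[
\big|\log\D(Z;\bx)-\Phi\big(\log p_1(Z),\dots,\log p_k(Z)\big)(\bx)\big|\le C\log^2N
\]
for all $\bx$ with entries in $[-N^2,N^2]$.
\end{proposition}

\begin{proof}
We use induction on $k$, the case $k=1$ being trivial. The statement is invariant under triangular congruence, so we may assume that $Z=\id$ at one site. For numbers or matrices, write $a\approx b$ if $e^{-C\log^2N}b\le a\le e^{C\log^2N}b$. All such relations below hold simultaneously outside an event of the stated probability.

By Theorem \ref{thm:stat}(i), $\tilde T_xR(x+2)=T_xR(x)$, where the $T_x,\tilde T_x$ are independent with law $\tau_{(\kappa,\dots,\kappa)}$. Split off the first row:
\[
R(x)=\begin{pmatrix}\sqrt{p(x)}&\sqrt{p(x)}\,\xi(x)\\0&R'(x)\end{pmatrix},\quad
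T_x=\begin{pmatrix}t_x&g_x\\0&T'_x\end{pmatrix},\quad
\tilde T_x=\begin{pmatrix}\tilde t_x&\tilde g_x\\0&\tilde T'_x\end{pmatrix}.
\]
Here $p=p_1(Z)$, and $Z'=R'^TR'$ is a walk of the same kind in dimension $k-1$, with pivots $p_2(Z),\dots,p_k(Z)$. With $q(x)=t_x^2p(x)=\tilde t_x^2p(x+2)$, we have
\[
\xi(x+2)-\xi(x)=q(x)^{-1/2}\big(g_xR'(x)-\tilde g_xR'(x+2)\big).
\]
Let $\E'$ denote expectation over the Gaussian vectors $g_x,\tilde g_x$ only. Under $\E'$, the process $\xi$ has independent centered Gaussian increments. The tails of the gamma law give $p(x)\approx q(x)\approx p(x+2)$. Hence, for $x<y$, the covariance of $\xi(y)-\xi(x)$ satisfies
\begin{equation}\label{eq:cov}
\Gamma(x,y)\approx\sum_{x\le z\le y}Z'(z)/p(z).
\end{equation}

Let $\bx$ be ordered, and apply \eqref{eq:CB} with $V_i=R(x_i)$. Group the terms according to the set $J=\{j_1<\dots<j_m\}$ of indices for which the first row is selected. The contribution of $J$ vanishes if $J$ is empty or if two of the points $x_{j_l}$ coincide. Otherwise, factor out the $\sqrt{p(x_{j_l})}$, subtract consecutive rows $(1,\xi(x_{j_l}))$ from each other, and expand along the first column. The $\E'$-expectation of the contribution is then
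\[
\frac1k\prod_{j\in J}p(x_j)\ \D\big(\Gamma(x_{j_1},x_{j_2}),\dots,\Gamma(x_{j_{m-1}},x_{j_m}),(Z'(x_i))_{i\notin J}\big).
\]
By \eqref{eq:cov}, monotonicity and multilinearity, this is
\[
\approx\sum_\bz\frac{p(x_1)\cdots p(x_k)}{p(z_1)\cdots p(z_{k-1})}\,\D(Z';\bz),
\]
where $\bz$ consists of one point in each interval $[x_{j_l},x_{j_{l+1}}]$, together with the points $x_i$, $i\notin J$.

As $J$ varies, the tuples so obtained are, once ordered, exactly those with $\bz\prec\bx$. Indeed, interlacing means that $\#\{i:x_i\le a\}-\#\{i:z_i\le a\}\in\{0,1\}$ for all $a$. It is therefore unaffected by adding or deleting a common point. After all common points have been deleted from an interlacing pair, the remaining $x_i$ are distinct, and their indices form a suitable $J$.

Finally, $\D(Z;\bx)$ is a nonnegative polynomial of degree at most $2k$ in the $g_x,\tilde g_x$. The number of tuples is polynomial in $N$, so Lemma \ref{lem:CW} and a union bound give
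\[
\D(Z;\bx)\approx\E'\D(Z;\bx)\approx\max_{\bz\prec\bx}\frac{p(x_1)\cdots p(x_k)}{p(z_1)\cdots p(z_{k-1})}\,\D(Z';\bz).
\]
The induction hypothesis and \eqref{eq:Phirec} finish the proof.
\end{proof}

\section{Convergence to the extended landscape}\label{sec:conv}

\subsection{Preliminaries}
We use the following known results.

\smallskip
\noindent\textbf{(L1)} \cite[Sections 1 and 6]{DZ21} The extended landscape is continuous and has independent increments in time. Its law is invariant under translations, time reversal and the scaling $\cL\mapsto q\cL(q^{-2}\bx,q^{-3}s;q^{-2}\by,q^{-3}t)$. For $s<r<t$,
\begin{equation}\label{eq:comp}
\cL(\bx,s;\by,t)=\max_\bz\{\cL(\bx,s;\bz,r)+\cL(\bz,r;\by,t)\}.
\end{equation}
For each $k$ and $T$ there is a random variable $R$, with all moments finite, such that for all $\bx,\by\in\R^k_\le$ and $-T\le s<t\le T$,
\begin{equation}\label{eq:shape}
\Big|\cL(\bx,s;\by,t)+\frac{\|\bx-\by\|^2}{t-s}\Big|\le R\,(1+\|\bx\|+\|\by\|)\,(t-s)^{1/4}.
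\end{equation}

\smallskip
\noindent\textbf{(L2)} There is a parabolic Airy line ensemble $\cA$ with $\cL(0^k,0;\cdot,1)=\Phi(\cA_1,\dots,\cA_k)$; see \cite{DZ21} and \cite[Section 2.4]{Dau}. There, the value at $\by$ is written as $\sum_i\cA_i(y_1)$ plus the last passage value across $\cA_k,\dots,\cA_1$ of $k$ disjoint paths from $y_1$ to $\by$. Recording the points $\bz$ at which the last $k-1$ paths enter the top line gives \eqref{eq:Phirec}. The stationary lines $\hat\cA_i(x)=\cA_i(x)+x^2$ satisfy $\E|\hat\cA_i(x)-\hat\cA_i(y)|^4\le C_i|x-y|^2$ \cite{DV21}. As $T\to\infty$, the processes
\[
B^{(T)}_i(x)=T^{1/3}\big(\hat\cA_i(T^{-2/3}x)-\hat\cA_i(0)\big),\qquad i\le k,
\]
converge in distribution to independent two-sided Brownian motions of variance $2$ \cite{CH,DV24}. We write $B=(B_1,\dots,B_k)$ for such a family.

\smallskip
\noindent\textbf{(L3)} \cite[Theorem 1.1]{DZ24} Let $\cM(p;q)$ be a real random function of pairs $p,q\in\Q^2$ with $p$ earlier than $q$. Suppose that $\cM(o;p)+\cM(p;q)\le\cM(o;q)$, that $\cM$ has independent increments in time, and that $\cM(p;\cdot)$ has the law of $\cL(p;\cdot)$ for each $p$. Then $\cM$ extends continuously to a directed landscape.

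\smallskip
\noindent\textbf{(L4)} \cite{Zha} The point-to-point free energies of the log-gamma polymer with weights $\nu_1$, rescaled as in \eqref{eq:height}, converge in distribution and locally uniformly to the directed landscape. In \cite{Zha} time is measured by rows. After rescaling, the two coordinate systems differ by a shear which tends to the identity. The values of $\sigma_N$ and $\chi_N$ can be read off from the one-point limits in \cite{BCD}.

\smallskip
The next lemma expresses the stationarity of the multi-path Busemann functions of \cite{DV24}. We include a proof of the form that we need.

\begin{lemma}\label{lem:mean}
If $B$ is independent of $\cL$, then for all $r<t$ and $\by\in\R^k_\le$,
\[
\E\max_\bx\{\Phi B(\bx)+\cL(\bx,r;\by,t)\}=\E\,\Phi B(\by).
\]
\end{lemma}

\begin{proof}
Take $r=0$ and let $\omega_T(\bx)=\cL(0^k,-T;\bx,0)-\cL(0^k,-T;0^k,0)$. By (L2) and scaling, $\omega_T$ has the law of $\bx\mapsto\Phi B^{(T)}(\bx)-\|\bx\|^2/T$. Kolmogorov's criterion bounds the $L^4$ norm of $\sup_{|x|\le2^j}|B_i^{(T)}(x)|$ by $C2^{j/2}$. Hence $\sup_x|B_i^{(T)}(x)|/(1+|x|)$ is bounded in $L^4$. By \eqref{eq:Lip} and \eqref{eq:shape}, the variables
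\[
\max_\bx\{\omega_T(\bx)+\cL(\bx,0;\by,t)\}
\]
have tight maximizers and are bounded in $L^2$. They converge in distribution to the maximum in the statement, and their expectations converge as well. By \eqref{eq:comp} and scaling, these expectations equal
\[
\E\,\omega_{T+t}(\by)+\big((T+t)^{1/3}-T^{1/3}\big)\,\E\cL(0^k,0;0^k,1),
\]
which tends to $\E\,\Phi B(\by)$.
\end{proof}

\subsection{The rescaled kernel}
From now on, choose $H=H_N$ so large that $\nu_k^H$ is within total variation distance $N^{-5}$ of $\nu_k$ for all $k\le d$. We work in the window $|x|,|\ell|\le N^2$ and set initial conditions to zero outside it. For large $N$, this does not affect a given compact region of the rescaled plane. The window has $O(N^4)$ vertices. By Proposition \ref{prop:law}, any one solution can therefore be coupled to agree in the window with the corresponding inverse-Wishart polymer, with probability tending to one. In particular, it suffices to prove Theorem \ref{thm:main} for solutions of the linear model. Define
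\[
\cK^N\Big(\frac\bx{\chi_N},\frac s{2N};\frac\by{\chi_N},\frac t{2N}\Big)=\frac{\log K_{s,t}(\bx,\by)+k(t-s)\psi(\kappa)}{\sigma_N}.
\]
In the rest of this section we use rescaled coordinates, and $s^\pm=s\pm\frac1{2N}$. For a solution started on a level other than $0$, the level $\ell$ in the centering of \eqref{eq:height} is counted from the start.

By \eqref{eq:eps}, for a given solution all errors in Proposition \ref{prop:linear} with arguments in the window are at most $\log^2N$ in absolute value, with probability tending to one. The sums have polynomially many terms. Hence
\begin{align}
\fh^N(\by,t)&=\max_{\bx'\sim\bx}\{\fh^N(\bx',s^-)+\cK^N(\bx,s;\by,t)\}+o(1),\label{eq:max1}\\
\cK^N(\bw,r;\by,t)&=\max_{\bx'\sim\bx}\{\cK^N(\bw,r;\bx',s^-)+\cK^N(\bx,s;\by,t)\}+o(1),\label{eq:max2}
\end{align}
where $o(1)$ tends to zero in probability, uniformly over the window.

\begin{theorem}\label{thm:kernel}
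Jointly in $k\le d$, the kernels $\cK^N$ converge in distribution to the extended landscape, locally uniformly on $\{(\bx,s;\by,t):s<t\}$.
\end{theorem}

It is enough to prove each convergence along a subsequence of any given subsequence. Given countably many tight sequences, Skorokhod's theorem allows us to pass to a subsequence and to realize the models on one probability space so that all of them converge almost surely. We call this \emph{passing to a coupling}. We always include among these sequences the errors $o(1)$ of the solutions under consideration.

\subsection{One path}

\begin{proposition}\label{prop:one}
Theorem \ref{thm:kernel} holds for $k=1$.
\end{proposition}

\begin{proof}
For $p=(x,s)\in\Q^2$, choose lattice points $p_N\to p$ on level $2\lfloor Ns\rfloor$. Let $p_N^-$ be a neighbor of $p_N$ on the previous level. Apply \eqref{eq:lin1} to the scalar solution whose source is $1$ at $p_N$ and $0$ elsewhere. Together with (L4), this shows that $\cK^N(p_N;\cdot)$ converges in distribution, locally uniformly, to $\cL(p;\cdot)$. By time reversal, the analogous statement holds for $\cK^N(\cdot\,;p_N^-)$.

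Pass to a coupling in which all these functions converge, and put $\cM(p;q)=\lim\cK^N(p_N;q_N^-)$. The triangle inequality follows from \eqref{eq:max2}. The increments are independent because they involve disjoint sets of levels. By (L3), $\cM$ extends to a directed landscape $\cL$. By continuity, the limits of $\cK^N(p_N;\cdot)$ and $\cK^N(\cdot\,;p_N^-)$ are $\cL(p;\cdot)$ and $\cL(\cdot\,;p)$.

Now let $u_N\to(p;q)$, where $p,q\in\R^2$ are arbitrary with $p$ earlier than $q$. Let $o,o'\in\Q^2$, with the time of $o$ strictly between those of $p$ and $q$, and with $o'$ earlier than $p$. Then \eqref{eq:max2} gives
\[
\cL(p;o)+\cL(o;q)\le\liminf\cK^N(u_N)\le\limsup\cK^N(u_N)\le\cL(o';q)-\cL(o';p).
\]
By continuity this extends to real $o,o'$. The supremum of the left side is $\cL(p;q)$ by \eqref{eq:comp}. By \eqref{eq:shape}, the right side tends to $\cL(p;q)$ when $o'$ approaches $p$ vertically.
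\end{proof}

The next estimate is the usual comparison with a stationary polymer of nonzero slope.

\begin{lemma}\label{lem:loc}
Let $r_N\to r$ be lattice times, let $Q\subset\R^k\times(r,\infty)$ be compact, and let $M>0$. Then
\[
\sup_\bx\ \sup_{(\by,t)\in Q}\big\{\cK^N(\bx,r_N;\by,t)+M\|\bx\|\big\}
\]
is bounded above in probability.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:minor} we may take $k=1$, and by translation $r_N=0^+$. Let $T$ be an integer larger than all times in $Q$. By \eqref{eq:max2} and Proposition \ref{prop:one}, it suffices to treat the single endpoint $(0,T)$. By symmetry we may restrict to $x\ge0$.

Consider the scalar stationary polymer of parameter $\kappa-u$, where $u=(M+1)/(2\sigma_N)$. Its initial height $\fh^N(\cdot,0)$ is a random walk with drift $M+1+o(1)$ and variance $2+o(1)$ per unit length. Kolmogorov's maximal inequality on dyadic intervals shows that $\sup_{x\ge0}\{Mx-\fh^N(x,0)\}$ is tight.

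In the first quadrant this polymer is the stationary model of \cite{Sep}. For $n=NT$,
\[
\E\log Z(n,n)=-n\big(\psi(\kappa-u)+\psi(\kappa+u)\big)=-2n\psi(\kappa)+O(N^{1/3}).
\]
The point $(n,n)$ lies within $O(N^{2/3})$ of the characteristic line. Hence $\operatorname{Var}\log Z(n,n)=O(N^{2/3})$ by \cite[Theorem 2.1]{Sep}, whose constants are uniform over compact sets of parameters. So $\fh^N(0,T)$ is tight. For the corresponding solution, \eqref{eq:max1} gives
\[
\cK^N(x,0^+;0,T)\le\fh^N(0,T)-\fh^N(x',0)+o(1),\qquad x'\sim x,
\]
and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:general}
If Theorem \ref{thm:kernel} holds for $k\le k_0$, then Theorem \ref{thm:main} holds for sets $I$ of size at most $k_0$.
\end{proposition}

\begin{proof}
The initial conditions are independent of the kernels. Pass to a coupling in which both converge, in which the variables in assumption (b) stay bounded above, and in which so do those of Lemma \ref{lem:loc}, for all integers $M$ and an exhausting sequence of sets $Q$.

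Let $(\by_N,t_N)\to(\by,t)$ with $t>0$, and use \eqref{eq:max1} with $s^-=0$. For any $\bx$, choose $\bx'_N\to\bx$ with $\fh^N_I(\bx'_N,0)\to\ff_I(\bx)$. This shows that $\liminf\fh_I^N(\by_N,t_N)$ is at least the right side of \eqref{eq:main}, which is not $-\infty$. By (b) and Lemma \ref{lem:loc} with $M$ large, the maximizers in \eqref{eq:max1} are then bounded. Along a subsequence where they converge to some $\bx$, the upper limit of $\fh_I^N(\by_N,t_N)$ is at most $\ff_I(\bx)+\cL(\bx,0;\by,t)$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:kernel} and \ref{thm:main}}
By Proposition \ref{prop:general}, it remains to prove Theorem \ref{thm:kernel}. We treat one value of $k$; the coupling below can be made for all $k\le d$ at once.

For each $r\in\Q$ and $j\in\mathbb N$, start a solution on level $2\lfloor Nr\rfloor$ from the $k\times k$ stationary initial condition of parameter $(\kappa,\dots,\kappa)$. These initial conditions are independent, and all the solutions use the same environment. We suppress the indices $r,j$. Let $\fh^N$ be the height function of the solution, and let $h_i^N$ be the height function of the scalar field $p_i(Z)$.

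By Donsker's theorem, the initial values of $h^N=(h^N_1,\dots,h^N_k)$ converge to $B$. By the maximal inequality, their suprema after division by $1+|x|$ are tight. Theorem \ref{thm:stat}(ii) and the scalar case of Theorem \ref{thm:main}, which is already proved, show that each $h_i^N$ separately converges in distribution on $\{t>r\}$. Its limit has the law of $\max_x\{B_1(x)+\cL(x,r;\cdot)\}$. In particular, the vector $h^N$ is tight.

Pass to a coupling in which the one-path kernel converges to a landscape $\cL$ and, for all $r,j$, the initial values converge to $B$ and $h^N\to h$ on $\{t>r\}$. We include in the coupling the growth bounds just mentioned, the bounds of Lemma \ref{lem:loc} at the starting times, the errors of Proposition \ref{prop:GT}, and the same objects for the time-reversed environment. The families $B$ are independent of each other and of $\cL$.

By Proposition \ref{prop:GT} and a union bound over levels, the initial value of $\fh^N$ converges locally uniformly to $\Phi B$. By \eqref{eq:Lip}, it grows at most linearly, uniformly in $N$. Likewise, on $\{t>r\}$,
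\[
\fh^N(\by,t)\longrightarrow\omega(\by,t):=\Phi\big(h(\cdot,t)\big)(\by)
\]
locally uniformly. By Theorem \ref{thm:stat}(i), $h(\cdot,t)-h(0,t)$ has the law of $B$. By Lemma \ref{lem:mean} with $k=1$, each $h_i(0,t)$ has mean zero. Therefore
\begin{equation}\label{eq:meanomega}
\E\,\omega(\by,t)=\E\,\Phi B(\by).
\end{equation}

For $u=(\bx,s;\by,t)$, let $\underline\cK(u)$ and $\overline\cK(u)$ be the infimum and the supremum of the limit points of $\cK^N(u_N)$, over all sequences $u_N\to u$. We must show that, almost surely, both equal $\cL(u)$ for all $u$.

\medskip
\noindent\textbf{Step 1: Lower bound for distinct endpoints.}
Let $\bx,\by\in\R^k_<$, and let $\pi=(\pi_1,\dots,\pi_k)$ be as in \eqref{eq:ext}. These paths stay at some distance $\delta>0$ from each other. Cut $[s,t]$ into intervals $[t_{l-1},t_l]$ of equal length $\eta$. For every permutation $\sigma\ne\id$, the rearrangement inequality gives
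\[
\sum_i\big(\pi_{\sigma(i)}(t_{l-1})-\pi_i(t_l)\big)^2\ge\sum_i\big(\pi_i(t_{l-1})-\pi_i(t_l)\big)^2+2\delta^2 .
\]
By \eqref{eq:shape}, when $\eta$ is small the identity is, for every $l$, the unique permutation maximizing $\sum_i\cL(\pi_{\sigma(i)}(t_{l-1}),t_{l-1};\pi_i(t_l),t_l)$. The right side of Lemma \ref{lem:minor} is then negligible compared with the product on its left side. So the $k$-path kernel over each interval converges to the sum of the one-path values. Concatenating by \eqref{eq:max2}, we get
\[
\underline\cK(u)\ge\sum_l\sum_i\cL(\pi_i(t_{l-1}),t_{l-1};\pi_i(t_l),t_l)\ge\sum_i\|\pi_i\|_\cL .
\]
Thus $\underline\cK(u)\ge\cL(u)$ whenever $\bx,\by\in\R^k_<$.

\medskip
\noindent\textbf{Step 2: Identification of the stationary solutions.}
By Step 1 and \eqref{eq:max1}, we have $\omega(\by,t)\ge\Phi B(\bx)+\cL(\bx,r;\by,t)$ for $\bx,\by\in\R^k_<$. By continuity this holds on $\R^k_\le$. After maximizing over $\bx$, the two sides have the same expectation, by \eqref{eq:meanomega} and Lemma \ref{lem:mean}. Both are continuous in $(\by,t)$. Hence, almost surely,
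\begin{equation}\label{eq:omega}
\omega(\by,t)=\max_\bx\{\Phi B(\bx)+\cL(\bx,r;\by,t)\}\qquad\text{for all }\by\in\R^k_\le,\ t>r.
\end{equation}

\medskip
\noindent\textbf{Step 3: Stationary data close to a narrow wedge.}
Fix $r\in\Q$ and a rational $\bw\in\R^k_<$. Let $\bw^{(1)}=\bw$, and let $\bw^{(i+1)}$ consist of the midpoints of consecutive entries of $\bw^{(i)}$. Define $f_1,\dots,f_k$ by
\[
(f_i-f_{i-1})(z)=-\min\big(1,\min_l|z-w^{(i)}_l|\big),\qquad f_0=0.
\]
Then $\Phi f\le0$, and $\Phi f$ vanishes in $\R^k_\le$ only at $\bw$. Indeed, the sum in \eqref{eq:Phi} vanishes exactly when each $\bz^{(i)}$ has its entries among those of $\bw^{(i)}$. Interlacing then forces $\bz^{(i)}=\bw^{(i)}$ successively for $i=k,k-1,\dots,1$.

For any $\delta>0$, a two-sided Brownian motion is bounded in absolute value by $\delta(1+|z|)$ on all of $\R$ with positive probability. The $f_i$ are Lipschitz and constant near $\pm\infty$. By the Cameron-Martin theorem and \eqref{eq:Lip}, for each integer $M\ge1$ the event
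\begin{equation}\label{eq:peak}
|\Phi B(\bx)-c_M-M\,\Phi f(\bx)|\le(1+\|\bx\|)/M\qquad\text{for all }\bx
\end{equation}
has positive probability, where $c_M=-M\sum_if_i(0)$. Almost surely it occurs for some index $j$, and this holds simultaneously for all $r,\bw,M$. Let $\omega_M$ be the corresponding limit.

Fix any $\by$ and $t>r$. By \eqref{eq:shape} and \eqref{eq:peak}, the maximizers in \eqref{eq:omega} for $\omega_M$ stay bounded as $M\to\infty$, and $\Phi f$ vanishes at their limit points. So these maximizers tend to $\bw$, and
\begin{equation}\label{eq:wedge}
\omega_M(\by,t)-c_M\longrightarrow\cL(\bw,r;\by,t).
\end{equation}

\medskip
\noindent\textbf{Step 4: Upper bound.}
Let $u=(\bx,s;\by,t)$ be arbitrary, and let $r<s$ be rational. By \eqref{eq:max1}, $\overline\cK(u)\le\omega_M(\by,t)-\omega_M(\bx,s)$. By \eqref{eq:wedge},
\[
\overline\cK(u)\le\cL(\bw,r;\by,t)-\cL(\bw,r;\bx,s).
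\]
Let $\bw\to\bx$, and then $r\uparrow s$. The last term tends to zero by \eqref{eq:shape}. Hence $\overline\cK(u)\le\cL(u)$.

\medskip
\noindent\textbf{Step 5: Lower bound for coinciding endpoints.}
Suppose first that $\bx\in\R^k_<$ and $\by\in\R^k_\le$. Let $\Lambda$ be the limit of $\cK^N(\bx_N,s_N;\by_N,t_N)$ along a subsequence, where the arguments tend to $u$. Fix a rational $r\in(s,t)$, and take $\bw$, $M$ and the corresponding solution as in Step 3. Write $r_N$ for its initial time.

Let $\bz_N$ attain the maximum in \eqref{eq:max1} for $\fh^N(\by_N,t_N)$, at time $r_N^+$. By Lemma \ref{lem:loc}, the $\bz_N$ are bounded. Along a further subsequence $\bz_N\to\bz$, and
\[
\cK^N(\bz_N,r_N^+;\by_N,t_N)\longrightarrow\omega_M(\by,t)-\Phi B(\bz).
\]
This limit is at least $\cL(\bz,r;\by,t)$ by \eqref{eq:omega}, and at most $\cL(\bz,r;\by,t)$ by Step 4. So $\bz$ is a maximizer in \eqref{eq:omega}. For large $M$ it is close to $\bw$, and its entries are distinct. Step 1 and \eqref{eq:max2} now give
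\[
\Lambda\ge\cL(\bx,s;\bz,r)+\cL(\bz,r;\by,t).
\]
Let $M\to\infty$ and take the supremum over $\bw$. By \eqref{eq:comp}, $\Lambda\ge\cL(u)$.

By time reversal, $\underline\cK(u)\ge\cL(u)$ also holds when $\bx\in\R^k_\le$ and $\by\in\R^k_<$. For general $u$, these two cases and \eqref{eq:max2} give $\underline\cK(u)\ge\cL(\bx,s;\bw,r)+\cL(\bw,r;\by,t)$ for all $\bw\in\R^k_<$. By continuity and \eqref{eq:comp}, $\underline\cK(u)\ge\cL(u)$. Together with Step 4, this completes the proof.\qed

\section{Laws of large numbers}\label{sec:lln}

In this section we return to lattice coordinates. We use the strong law for martingales: if $X_j$ is $\mathcal F_{j+1}$-measurable and $\sup_j\E X_j^2<\infty$, then $J^{-1}\sum_{j\le J}(X_j-\E[X_j|\mathcal F_j])\to0$ almost surely.

\subsection{The model on the quadrant}

\begin{proof}[Proof of Theorem \ref{thm:lln}(i)]
Put $f=-2d\psi(\kappa)$. Each diagonal entry of $Z$ is a log-gamma polymer, so $n^{-1}\log Z_{ii}(n,n)\to-2\psi(\kappa)$ almost surely \cite{Sep}. Hadamard's inequality gives $\limsup n^{-1}\log|Z(n,n)|\le f$.

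For the lower bound, fix $\delta>0$ and $N$. For $j\ge1$, let
\[
X_j=\log|Z_{2N(j+1)}(0)|-\log|Z_{2Nj}(0)|,
\]
and let $\mathcal F_j$ be generated by the weights up to level $2Nj$. Given $\mathcal F_j$, regard that level as an initial condition, and couple the polymer with a solution of the linear model. Keeping one term in \eqref{eq:lin1} bounds $X_j$ below by $\log K_{1,2N}(1^d,0^d)+\varepsilon$ on the event that the coupling succeeds. By Theorem \ref{thm:kernel},
\[
\PP\big(X_j<N(f-\delta)\,\big|\,\mathcal F_j\big)\le\eta_N
\]
for a deterministic sequence $\eta_N\to0$.

By monotonicity of the determinant, $X_j$ is also at least the sum of $\log|W|$ along a fixed path of $2N$ vertices. This sum is independent of $\mathcal F_j$ and has $L^2$ norm $O(N)$. Hence $\min(X_j,Nf)$ is bounded in $L^2$ uniformly in $j$, and its conditional mean is at least $N(f-\delta-C\sqrt{\eta_N})$. The martingale law gives
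\[
\liminf n^{-1}\log|Z(n,n)|\ge f-\delta-C\sqrt{\eta_N}
\]
along multiples of $N$. The same bound by a path extends this to all $n$. Let $N\to\infty$ and $\delta\to0$.
\end{proof}

\subsection{The model on a strip}

\begin{proof}[Proof of Theorem \ref{thm:lln}(ii)]
The strip consists of the positions $0\le x\le L$. From level $L$ onwards, the configurations $Z_\ell$ form a Markov chain, which is homogeneous along even levels. Section \ref{sec:lin} applies without change if we keep only the vertices of the strip and give the boundary vertices their own values of $\kappa$. Put
\[
\bar Z_\ell=\sum_xZ_\ell(x),\qquad\text{so that}\quad|\bar Z_\ell|=\sum_\bx\D(Z_\ell;\bx).
\]
We have $\lambda_d(W)S\le W\star S\le\lambda_1(W)S$. Any two vertices at least $L$ levels apart are joined by a directed path in the strip. Hence, for $t\ge\ell+L$ and every $y$,
\begin{equation}\label{eq:mix}
e^{-\zeta}\bar Z_\ell\le Z_t(y)\le e^{\zeta}\bar Z_\ell,\qquad\zeta=\sum\big(1+|\log\lambda_1(W)|+|\log\lambda_d(W)|\big),
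\end{equation}
where the sum runs over the weights on levels $\ell+1,\dots,t$.

\medskip
\noindent\textbf{Step 1: Existence of the limit.}
Start the chain from a deterministic positive definite configuration on an even level, relabeled $0$, and let $n>L$. In the linear model, apply \eqref{eq:lin1} with $\ell=L+1$, and use \eqref{eq:mix} to compare each $\D(S_{L+1};\bx)$ with $|\bar Z_0|$. This gives
\[
\E\,\Big|\log\frac{|\bar Z_{2n}|}{|\bar Z_0|}-\log\sum_{\bx,\by}K_{L+1,2n}(\bx,\by)\Big|\le C,
\]
where $C$ depends neither on $n$, nor on $H$, nor on the configuration. The kernel does not involve the configuration. So the values of $\E\log(|\bar Z_{2n}|/|\bar Z_0|)$ for any two configurations differ by at most $2C$. By Proposition \ref{prop:law} and the $L^2$ bound from \eqref{eq:mix}, we may let $H\to\infty$. The same statement therefore holds for the inverse-Wishart polymer.

Let $a_n$ be this expectation for one reference configuration. For an arbitrary initial condition, the increments $\log|\bar Z_{2n(j+1)}|-\log|\bar Z_{2nj}|$, $j\ge1$, are bounded in $L^2$ and have conditional means within $2C$ of $a_n$. By the martingale law and \eqref{eq:mix}, almost surely all limit points of $m^{-1}\log|Z(m,m)|$ lie within $2C/n$ of $a_n/n$. This holds for every $n>L$. So $a_n/n$ converges, and $m^{-1}\log|Z(m,m)|$ has the same limit.

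\medskip
\noindent\textbf{Step 2: The value when $u+v=0$.}
Take as initial row the random walk started from $\id$ with $\Wi(\theta-u)$ increments. Let $dg$ be the Haar measure on the unimodular group $\mathrm{GL}_d$, normalized so that its image under $g\mapsto g^Tg$ is $\mu$. By Lemma \ref{lem:corner}, under $dg\otimes\PP$ the field $g^TZg$ is the polymer started from the same walk with a $\mu$-distributed first matrix. This $\sigma$-finite law is stationary from row to row \cite[Theorem 1.19]{BO}.

Put $Y_m=|Z(m+1,m)|/|Z(m,m)|$, which is invariant under congruence. Choose $\phi\ge0$ with $\int\phi\,d\mu=1$. By left invariance of $dg$, we have $\int\phi(g^TXg)\,dg=1$ for every $X\in\mathcal P_d$. Hence, for every measurable $F\ge0$,
\[
\E F(Y_m)=\int\E\big[\phi\big(g^TZ(m,m)g\big)F(Y_m)\big]\,dg .
\]
By stationarity, the right side does not depend on $m$. So $Y_m$ is distributed as the determinant of a $\Wi(\theta-u)$ matrix. By the recurrence on the boundary, $|Z(m+1,m+1)|/|Z(m+1,m)|$ is the determinant of a $\Wi(\theta+u)$ matrix.

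For $W\sim\Wi(a)$ we have $\E\log|W|=-\psi_d(a)$. Thus $n^{-1}\log|Z(n,n)|$ has mean $-\psi_d(\theta-u)-\psi_d(\theta+u)$. It is a sum of two averages of identically distributed integrable variables, so it is uniformly integrable. Its almost sure limit is constant by Step 1, and therefore equals this mean.
\end{proof}

\begin{thebibliography}{COSZ14}

\bibitem[ABO23]{ABO} J.~Arista, E.~Bisi and N.~O'Connell. Matrix Whittaker processes. \emph{Probab. Theory Related Fields} 187 (2023).

\bibitem[BCD21]{BCD} G.~Barraquand, I.~Corwin and E.~Dimitrov. Fluctuations of the log-gamma polymer free energy with general parameters and slopes. \emph{Probab. Theory Related Fields} 181 (2021).

\bibitem[BL23]{BLD} G.~Barraquand and P.~Le Doussal. A stationary model of non-intersecting directed polymers. \emph{J. Phys. A} 56 (2023).

\bibitem[BO25]{BO} G.~Barraquand and Z.~Ouyang. Stationary inverse-Wishart polymers. arXiv preprint, November 2025.

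\bibitem[BCR13]{BCR} A.~Borodin, I.~Corwin and D.~Remenik. Log-gamma polymer free energy fluctuations via a Fredholm determinant identity. \emph{Comm. Math. Phys.} 324 (2013).

\bibitem[CW01]{CW} A.~Carbery and J.~Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$. \emph{Math. Res. Lett.} 8 (2001).

\bibitem[CH14]{CH} I.~Corwin and A.~Hammond. Brownian Gibbs property for Airy line ensembles. \emph{Invent. Math.} 195 (2014).

\bibitem[COSZ14]{COSZ} I.~Corwin, N.~O'Connell, T.~Sepp\"al\"ainen and N.~Zygouras. Tropical combinatorics and Whittaker functions. \emph{Duke Math. J.} 163 (2014).

\bibitem[Dau23]{Dau} D.~Dauvergne. The 27 geodesic networks in the directed landscape. arXiv:2302.07802.

\bibitem[DOV22]{DOV} D.~Dauvergne, J.~Ortmann and B.~Vir\'ag. The directed landscape. \emph{Acta Math.} 229 (2022).

\bibitem[DV21]{DV21} D.~Dauvergne and B.~Vir\'ag. Bulk properties of the Airy line ensemble. \emph{Ann. Probab.} 49 (2021).

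\bibitem[DV24]{DV24} D.~Dauvergne and B.~Vir\'ag. The directed landscape from Brownian motion. arXiv:2405.00194.

\bibitem[DZ21]{DZ21} D.~Dauvergne and L.~Zhang. Disjoint optimizers and the directed landscape. arXiv:2102.00954.

\bibitem[DZ24]{DZ24} D.~Dauvergne and L.~Zhang. Characterization of the directed landscape from the KPZ fixed point. arXiv:2412.13032.

\bibitem[FK94]{FK} J.~Faraut and A.~Kor\'anyi. \emph{Analysis on Symmetric Cones}. Oxford University Press, 1994.

\bibitem[KL24]{KLD} A.~Krajenbrink and P.~Le Doussal. Integrable matrix probabilistic diffusions and the matrix stochastic heat equation. arXiv:2410.01764.

\bibitem[MQR21]{MQR} K.~Matetski, J.~Quastel and D.~Remenik. The KPZ fixed point. \emph{Acta Math.} 227 (2021).

\bibitem[Mui82]{Mui} R.~J.~Muirhead. \emph{Aspects of Multivariate Statistical Theory}. Wiley, 1982.

\bibitem[OCo21]{OC} N.~O'Connell. Interacting diffusions on positive definite matrices. \emph{Probab. Theory Related Fields} 180 (2021).

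\bibitem[OV96]{OV} G.~Olshanski and A.~Vershik. Ergodic unitarily invariant measures on the space of infinite Hermitian matrices. \emph{Amer. Math. Soc. Transl. Ser. 2} 175 (1996).

\bibitem[Sep12]{Sep} T.~Sepp\"al\"ainen. Scaling for a one-dimensional directed polymer with boundary conditions. \emph{Ann. Probab.} 40 (2012).

\bibitem[Zha25]{Zha} X.~Zhang. Convergence from the log-gamma polymer to the directed landscape. arXiv:2505.05685.

\end{thebibliography}

\end{document}
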